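\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}

\title{Anosov flows with constant periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth contact Anosov flow whose closed orbits all have the same Lyapunov exponents is, up to finite covers, smoothly conjugate to the geodesic flow of a locally symmetric space. Nothing is assumed about the manifold, the exponents or the Jordan blocks. Without the contact form this fails even topologically: there are real analytic Anosov flows with constant periodic exponents that are not orbit equivalent to algebraic flows.
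\end{abstract}

\maketitle

\section{Introduction}

A flow $\varphi^t$ on a closed manifold $M$, generated by a vector field $X$, is Anosov if there is a continuous invariant splitting $TM=E^s\oplus\R X\oplus E^u$ in which $E^s$ is uniformly contracted and $E^u$ is uniformly expanded. It is \emph{contact} if $X$ is the Reeb field of a contact form. Geodesic flows in negative curvature are the basic examples. The linear Poincar\'e maps of the closed orbits make up the \emph{periodic data} of the flow. The periodic data of algebraic flows have the following property, and this paper asks whether that property characterizes them.

\begin{defn}
A flow has \emph{constant periodic exponents} if there is a list of numbers $\chi_1,\ldots,\chi_k$ such that, for every closed orbit of period $\ell$, the eigenvalues of its Poincar\'e map have moduli $e^{\chi_1\ell},\ldots,e^{\chi_k\ell}$.
\end{defn}

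We give two answers. For contact flows it is yes, in every dimension. For general volume preserving flows it is no, already in dimension four.

Most of what is known about periodic data compares a system with an algebraic model that is given in advance. For diffeomorphisms of tori the subject goes back to de la Llave, Marco and Moriy\'on. Global results were obtained by DeWitt and Gogolev \cite{DG}, by Kalinin and Sadovskaya \cite{KS26}, and for all irreducible automorphisms by Wang \cite{Wang}. Constant exponents do not always give a smooth conjugacy. De la Llave \cite{dlL92,dlL02} found counterexamples, some of them with Jordan blocks, and DeWitt \cite{DeWitt} identified the additional periodic invariant that Jordan blocks carry on $\mathbb{T}^4$.

For flows in dimension three our question is answered by the entropy rigidity theorems of Katok \cite{Katok}, Foulon \cite{Foulon}, and De Simoi, Leguil, Vinhage and Yang \cite{DSLVY}. In higher dimensions, Sadovskaya \cite{Sad} treated uniformly quasiconformal contact flows. Butler treated geodesic flows with one unstable exponent on each closed orbit \cite{Bu1}, and flows already known to be orbit equivalent to a symmetric one \cite{Bu2}. He conjectured that for geodesic flows the topological assumption is unnecessary \cite[Conj.~1.4]{Bu2}. A recent preprint \cite{OAI} proves Katok's entropy conjecture for negatively curved Riemannian metrics. For those metrics Theorem \ref{thm:main} below also follows from that work, which we do not use. For a general contact flow there is no Riemannian metric, no time reversing symmetry and no sphere at infinity. To our knowledge the question was open for such flows in every dimension above three.

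Since no model is given, we have to build one. At each point there are formal coordinates in which the flow is linear up to resonances. The changes of coordinates along stable and unstable leaves are only H\"older in the base point. We take their Zariski closures, and so obtain a Lie algebra $\mf{s}$ of formal contact vector fields. It is defined in Section \ref{sec:algebra}. The proof then has two parts, in both of which $\varphi^t$ is a $C^\infty$ contact Anosov flow with constant periodic exponents.

\begin{prop}\label{prop:simple}
The Lie algebra $\mf{s}$ is non-abelian and has no closed ideals other than $0$ and $\mf{s}$.
\end{prop}

\begin{prop}\label{prop:smooth}
The Lie algebra $\mf{s}$ is finite dimensional, and $E^s$ and $E^u$ are $C^\infty$.
\end{prop}

Together with the theorem of Benoist, Foulon and Labourie \cite{BFL}, these give our main result.

\begin{thm}\label{thm:main}
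Let $\varphi^t$ be a $C^\infty$ contact Anosov flow on a closed connected manifold. Then $\varphi^t$ has constant periodic exponents if and only if a finite cover of it is $C^\infty$ conjugate to a finite cover of the geodesic flow of a closed locally symmetric manifold of negative curvature.
\end{thm}

In particular, the Jordan blocks studied in \cite{dlL02,DeWitt} never occur in a contact flow with constant periodic exponents. The theorem applies to all Anosov geodesic flows of Finsler metrics, reversible or not. Our second result shows that the contact form cannot be dispensed with.

\begin{thm}\label{thm:example}
Over every closed hyperbolic $3$-manifold that fibers over the circle there is a circle bundle carrying a real analytic Anosov flow with the following properties.
\begin{enumerate}
\item It has constant periodic exponents $1,1,-2$, and no Jordan blocks.
\item It preserves an analytic volume, which is the measure of maximal entropy.
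\item It has no global cross section, and is not orbit equivalent to an algebraic flow.
\end{enumerate}
\end{thm}

The underlying topological flows, built from Cannon--Thurston maps, are those by which Fenley, Mann and Potrie \cite{FMP} disproved Verjovsky's conjecture. What we add is an analytic structure in which the exponents are constant.

Several ideas in the proof of Theorem \ref{thm:main} have precedents. The formal coordinates are a two-sided version of non-stationary normal forms \cite{GK}. The coefficients of our coordinate changes are relatives of the templates of Tsujii and Zhang \cite{TZ}. A Lie algebra of local symmetries is central to \cite{BFL}, where it comes from a splitting assumed to be smooth. Here it is constructed first, and smoothness is the conclusion.

Our argument uses infinite differentiability, and it uses all of the exponents. We do not know the answer to the following question.

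\begin{question}
Is a contact Anosov flow of dimension at least five algebraic as soon as its contact volume has maximal entropy?
\end{question}

\subsection{Outline of proof}
\begin{enumerate}
\item We construct formal coordinates at every point, and transport them along stable leaves, unstable leaves and orbits.
\item We compare the coordinates at two points of a leaf. The Zariski closures of the resulting maps are two groups, with Lie algebras $\mf{z}^+$ and $\mf{z}^-$.
\item Going around small quadrilaterals, we show that $[\mf{z}^+,\mf{z}^-]$ contains no new directions, apart from ones controlled by the periodic data.
\item The contact condition makes the resulting algebra $\mf{s}$ simple.
\item Cartan's classification leaves two infinite dimensional candidates over each of $\R$ and $\C$. H\"older estimates exclude them.
\item Finite dimensionality gives smoothness of $E^s$ and $E^u$.
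\end{enumerate}
Theorem \ref{thm:example} is proved in Section \ref{sec:example}, which is independent of the rest.

\section{Preliminaries}

Until Section \ref{sec:example}, $\varphi^t$ is the Reeb flow of a $C^\infty$ contact form $\theta$ on a closed connected manifold $M^{2n+1}$. It is Anosov and has constant periodic exponents. As $d\theta$ is invariant, the exponents are $\pm\lambda_1,\ldots,\pm\lambda_n$ with $0<\lambda_1\le\cdots\le\lambda_n$. The contact volume is ergodic, closed orbits are dense, and every weak stable or weak unstable leaf is dense. We write $W^s,W^u$ for the strong foliations and $W^{cs},W^{cu}$ for the weak ones.

A function of $t$ is \emph{tempered} if it is $O(e^{\epsilon|t|})$ for every $\epsilon>0$. The next lemma is essentially known, and is proved in the appendix.

\begin{lem}\label{lem:splitting}
Let $A^t$ be a smooth linear cocycle over $\varphi^t$ with constant periodic exponents. There is a H\"older invariant splitting $\bigoplus_\chi\mc{V}_\chi$ such that $e^{-\chi t}A^t\vert_{\mc{V}_\chi}$ is tempered for $t\in\R$, uniformly in the base point. For $q\in W^s(p)$ there is a unique linear map $H_{pq}\colon\mc{V}_\chi(p)\to\mc{V}_\chi(q)$ such that $e^{-\chi t}A^tv$ and $e^{-\chi t}A^tH_{pq}v$ approach each other exponentially fast as $t\to+\infty$. It is H\"older in $(p,q)$. The same holds along $W^u$ as $t\to-\infty$.
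\end{lem}

\subsection{The formal model}
On $\V=\R\times\R^n\times\R^n$, with coordinates $(z,u,s)$, put
\[
\theta_0=dz+\sum u_i\,ds_i,\qquad \HH=\sum\lambda_i(u_i\partial_{u_i}-s_i\partial_{s_i}),
\]
and let $\delta^t$ be the flow of $\HH$. A formal vector field $a$ has \emph{weight} $w$ if $\delta^t_*a=e^{wt}a$. A \emph{formal map} is a power series $F\colon\V\to\V$ at $0$, with constant term allowed. A term of $F$ has weight $w$ if it is multiplied by $e^{wt}$ in $\delta^tF\delta^{-t}$.

Let $\mf{P}$ be the Lie algebra of formal vector fields preserving $\theta_0$, with the topology of coefficientwise convergence. The map $a\mapsto\theta_0(a)$ identifies it with the Poisson algebra $\R[[u,s]]$, and the words monomial, degree and order will refer to this description. The central field $\partial_z$ corresponds to $1$. The monomial $u^\alpha s^\beta$ has weight $\lambda\cdot\beta-\lambda\cdot\alpha$. Let $\tau(a)$ be the constant term of $\theta_0(a)$. Cartan's formula gives
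\begin{equation}\label{eq:tau}
\tau([a,b])=d\theta_0(a(0),b(0)).
\end{equation}

Write $\mf{P}=\mf{P}^-\oplus\mf{P}^0\oplus\mf{P}^+$ according to the sign of the weight. For $c>0$, the monomials with $\lambda\cdot\beta\ge c$ span a closed ideal of $\mf{P}^+$ of finite codimension, which is normalized by $\mf{P}^0$. The quotient $\mf{P}^+_c$ is positively graded, hence nilpotent. So $G^+=\exp\mf{P}^+$ is an inverse limit of unipotent algebraic groups. It consists of the formal maps $T$ that preserve $\theta_0$ and for which every term of $T-\Id$ has positive weight. These can be composed because each power of $s$ is accompanied by only finitely many powers of $u$. Products, inverses and logarithms are polynomial in each coefficient. The group $G^+$ acts on the $u$-plane $\{z=s=0\}$ through a finite dimensional quotient. We define $\mf{P}^-_c$ and $G^-$ symmetrically.

Finally, $G^0$ is the group of formal diffeomorphisms that fix $0$, preserve $\theta_0$ and commute with $\delta^t$. It acts on each $\mf{P}^\pm_c$ through a finite jet.

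\subsection{Frames}
A \emph{formal coordinate system} at $p$ is the Taylor series $\Phi$ of a local diffeomorphism $(M,p)\to(\V,0)$. We move it to $\varphi^tp$ by setting
\[
\Phi^t=\delta^t\circ\Phi\circ\varphi^{-t}.
\]
Call $\Phi$ \emph{adapted} if $\Phi^*\theta_0=\theta$ and every finite jet of $\Phi^t$ and of its inverse is tempered in $t$.

Adapted systems exist. Indeed, apply Lemma \ref{lem:splitting} to the bundle of $r$-jets of functions vanishing at the base point. Its periodic exponents are sums of those of $T^*M$, so they are constant. The splittings are compatible as $r$ varies, so we can choose coordinates each of which lies in a single summand for all $r$. These satisfy the growth condition. In them the invariant form $\theta$ is tempered under $\delta^t$, hence $\delta^t$-invariant, and the equivariant formal Darboux theorem brings it to $\theta_0$. For the same reason, two adapted systems at a point differ by an element of $G^0$.

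Let $q\in W^s(p)$. Applying $H_{pq}$ to the coordinate functions of $\Phi$ gives the unique adapted system $\Phi_q$ at $q$ such that the jets of $\Phi^t$ and $(\Phi_q)^t$ are exponentially close as $t\to+\infty$. We define $\Phi_q$ for $q\in W^u(p)$ in the same way. By uniqueness, these two kinds of transport commute with $G^0$ and with $\Phi\mapsto\Phi^t$.

Fix an adapted system at a periodic point. A \emph{frame} is a system obtained from it by finitely many stable, unstable and flow transports. The frames at any point form one orbit of a fixed subgroup $K\subset G^0$, the holonomy group. By the local product structure, every frame extends to a local section of frames whose jets are H\"older. A set of frames is \emph{bounded} if each jet of the frames and of their inverses is bounded. There is a bounded set containing a frame at every point. The following lemma is also proved in the appendix.

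\begin{lem}\label{lem:unimodular}
All eigenvalues of the linear part of an element of $K$ have modulus one.
\end{lem}

It follows that the eigenvalues of $K$ on $\mf{P}^\pm_c$, and on polynomials on these spaces, have modulus one. Let $\mf{k}$ be the Lie algebra of the closure of the group of linear parts of $K$. Its elements have purely imaginary eigenvalues.

\section{Changes of coordinates along leaves}

Formal coordinates at different points cannot be compared directly. They can be compared asymptotically, when the points approach each other exponentially fast. We set up a ring in which such comparisons become identities.

Let $\mc{R}$ be the ring of tempered real sequences $(a_j)_{j\ge0}$, modulo those that are $O(e^{-Nj})$ for every $N$. Let $\mf{m}$ be the ideal of exponentially small sequences. By Borel's summation argument, a series whose $k$th term is $O(e^{-d_kj})$, with $d_k\to\infty$, has a well defined sum in $\mc{R}$. Hence the formal maps with coefficients in $\mc{R}$ that are congruent to $\Id$ modulo $\mf{m}$ form a group $\mc{G}$.

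For a frame $\Phi$, let $\Phi^{[N]}$ be its Taylor polynomial of degree $N$ in exponential coordinates at its base point. Suppose that $(\Phi_j)$ and $(\Phi'_j)$ are tempered sequences of frames whose base points and jets are exponentially close. Expand $\Phi_j^{[N]}$ at the base point of $\Phi_j'$, compose with $(\Phi_j')^{-1}$, and let $N\to\infty$. This defines an element $\langle\Phi_j,\Phi'_j\rangle$ of $\mc{G}$ that preserves $\theta_0$. Taylor's formula gives the chain rule
\begin{equation}\label{eq:chain}
\langle\Phi_j,\Phi'_j\rangle\,\langle\Phi'_j,\Phi''_j\rangle=\langle\Phi_j,\Phi''_j\rangle .
\end{equation}

\begin{lem}\label{lem:transition}
Let $\Phi$ be a frame at $p$ and let $x\in W^u(p)$. There is a unique $T=T^+_\Phi(x)\in G^+$ such that
\begin{equation}\label{eq:defT}
(\delta^{-j}T\delta^{j})_{j}=\langle\Phi^{-j},(\Phi_x)^{-j}\rangle\quad\text{in }\mc{G}.
\end{equation}
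It has the following properties.
\begin{enumerate}
\item For $k\in K$, $t\in\R$ and $x'\in W^u(p)$,
\[
T^+_{k\Phi}(x)=kTk^{-1},\qquad T^+_{\Phi^t}(\varphi^tx)=\delta^tT\delta^{-t},\qquad T^+_\Phi(x')=T\circ T^+_{\Phi_x}(x').
\]
\item If the frames $\Phi_j$ are bounded and $x_j$ approaches their base points exponentially fast along $W^u$, then $(T^+_{\Phi_j}(x_j))_j=\langle\Phi_j,(\Phi_j)_{x_j}\rangle$.
\item Each coefficient of $T$ is H\"older in $(\Phi,x)$. If $\Phi$ is bounded and the leafwise distance $\rho$ from $p$ to $x$ is at most $1$, then a coefficient of weight $w$ of $\log T$ is $O(\rho^{w/\lambda_n-\epsilon})$ for every $\epsilon>0$.
\item Each jet of $T^+_\Phi(x)\circ\Phi_x$ is a smooth function of $x\in W^u_{loc}(p)$, uniformly for bounded $\Phi$. Near $p$, the map $x\mapsto T^+_\Phi(x)(0)$ is a diffeomorphism onto an open subset of the $u$-plane.
\end{enumerate}
In the same way, for $y\in W^s(p)$ one obtains $T^-_\Phi(y)\in G^-$.
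\end{lem}

\begin{proof}
Consider the smooth maps $\Theta_j=\delta^j\circ(\Phi^{-j})^{[N]}\circ\varphi^{-j}$, which are defined near $x$ for large $j$. The maps
\[
\delta^1\circ(\Phi^{-j-1})^{[N]}\circ\varphi^{-1}\qquad\text{and}\qquad(\Phi^{-j})^{[N]}
\]
have the same $N$-jet at $\varphi^{-j}p$, and tempered derivatives. The distance from $\varphi^{-j}p$ to $\varphi^{-j}x$ is $O(\rho e^{-\lambda_1j/2})$. Hence the $r$-jet of $\Theta_{j+1}-\Theta_j$ at $x$ is
\begin{equation}\label{eq:increment}
O\big(e^{C_rj}(\rho e^{-\lambda_1j/2})^{N-r}\big),
\end{equation}
where $C_r$ does not depend on $N$. Increasing $N$ changes the $r$-jet of $\Theta_j$ by an amount with the same bound. So for large $N$ these $r$-jets converge to a limit independent of $N$. Together the limits define a formal map $\Theta$ at $x$. Put $T=\Theta\circ\Phi_x^{-1}$.

We have $\delta^{-j}\Theta_j\Phi_x^{-1}\delta^j=(\Phi^{-j})^{[N]}\circ((\Phi_x)^{-j})^{-1}$. As $N$ is arbitrary, the tail of \eqref{eq:increment} gives \eqref{eq:defT}. Conjugation by $\delta^j$ changes each coefficient by an exponential factor, so \eqref{eq:defT} determines $T$. The right side of \eqref{eq:defT} preserves $\theta_0$ and is congruent to $\Id$ modulo $\mf{m}$. Therefore $T\in G^+$. Uniqueness and \eqref{eq:chain} give (1).

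Summing \eqref{eq:increment} from $j=0$ shows that the $r$-jets of $\Theta$ and $\Phi^{[N]}$ at $x$ differ by $O(\rho^{N-r})$. This gives (2). The coefficients of $T$ are exponentially convergent limits of functions whose H\"older constants grow at most exponentially, so they are H\"older. For the bound in (3), flow for time $t=\log(1/\rho)/(\lambda_n+\epsilon)$. The two points stay a bounded distance apart, and $\Phi^t$ differs from a bounded frame by a tempered element of $K$. Now apply (1).

Finally, all jets of the maps $\Theta_j$ converge uniformly on $W^u_{loc}(p)$, and their derivatives along the leaf are given by higher jets. Since $\Theta=\Phi$ at $p$, this proves (4).
\end{proof}

\section{The Lie algebra of the flow}\label{sec:algebra}

A closed subspace of $\mf{P}$ is \emph{graded} if it is $\delta^t$-invariant. It is then the closure of the sum of its weight spaces.

\subsection{Zariski closures}

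\begin{lem}\label{lem:closure}
There is a closed, graded, $K$-invariant subalgebra $\mf{z}^+\subset\mf{P}^+$ with the following properties.
\begin{enumerate}
\item $\log T^+_\Phi(x)\in\mf{z}^+$ for all $\Phi$ and $x$.
\item For all $c$ and $D$ there is an open dense set $\mc{U}\subset M$ such that, for any frame $\Phi$ at a point $p\in\mc{U}$, a polynomial of degree at most $D$ on $\mf{P}^+_c$ that vanishes at $\log T^+_\Phi(x)$ for all $x\in W^u(p)$ vanishes on $\mf{z}^+$.
\item Evaluation at $0$ maps $\mf{z}^+$ onto the $u$-plane.
\end{enumerate}
There is a corresponding subalgebra $\mf{z}^-\subset\mf{P}^-$.
\end{lem}

\begin{proof}
Fix $c$ and $D$. For a frame $\Phi$ at $p$, let $F_\Phi$ be the space of polynomials of degree at most $D$ on $\mf{P}^+_c$ that vanish at every $\log T^+_\Phi(x)$. By Lemma \ref{lem:transition}, $F_{k\Phi}=kF_\Phi$ and $F_{\Phi^t}=\delta^tF_\Phi$. The dimension of $F_\Phi$ depends only on $p$ and is upper semicontinuous. The set $\mc{U}$ where it is minimal is open and invariant, so it is dense and has full measure. Over $\mc{U}$ the space $F_\Phi$ is locally cut out by finitely many evaluations, so it is locally H\"older. We claim that it is the same space $F$ for all frames over $\mc{U}$.

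If $p\in\mc{U}$ has period $\ell$, then $\Phi^\ell=k\Phi$ for some $k\in K$, and $F_\Phi$ is invariant under $k^{-1}\delta^\ell$. The element $k$ commutes with $\delta^t$ and has eigenvalues of modulus one. So the weight decomposition is the decomposition by moduli of eigenvalues of $k^{-1}\delta^\ell$, and $F_\Phi$ is graded. By continuity $F_\Phi$ is graded over all of $\mc{U}$. Hence $F_{\Phi^t}=F_\Phi$ there.

Next let $p\in\mc{U}$ be forward recurrent and let $q\in W^s(p)$. Then $q\in\mc{U}$. The frames $\Phi^t$ and $(\Phi_q)^t$ are tempered and exponentially close. So, at times when $\varphi^tp$ returns near $p$, the spaces $F_{\Phi^t}=F_\Phi$ and $F_{(\Phi_q)^t}=F_{\Phi_q}$ are exponentially close. Thus they are equal. By continuity this holds for any two points of $\mc{U}$ on a stable leaf, and likewise on an unstable leaf. Any path made of stable, unstable and orbit segments can be perturbed so that all its corners lie in $\mc{U}$. The claim follows. In particular $F$ is $K$-invariant, and by continuity $F\subset F_\Phi$ for every frame.

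Now take $p$ backward recurrent and lying in $\mc{U}$ for all integers $c$ and $D$. Then all of $W^u(p)$ lies in these sets. Let $Z_c\subset\exp\mf{P}^+_c$ be the Zariski closure of $\{T^+_\Phi(x):x\in W^u(p)\}$. By the claim it does not change when $\Phi$ is replaced by $\Phi_x$. Lemma \ref{lem:transition}(1) therefore gives $Z_c=T^+_\Phi(x)Z_c$ for every $x$. So $Z_c$ is a Zariski closed submonoid of a unipotent group, and hence is the exponential of a subalgebra. The projections between the groups $Z_c$ have closed and Zariski dense images, so they are onto. Let $\mf{z}^+$ be the inverse limit of their Lie algebras. It satisfies (1) and (2). By Lemma \ref{lem:transition}(4), the orbit of $0$ under $\exp\mf{z}^+$ has interior in the $u$-plane, which gives (3).
\end{proof}

\subsection{Quadrilaterals}
Let $\mf{z}^0$ be the set of $a\in\mf{P}^0$ that normalize $\mf{z}^+$ and $\mf{z}^-$ and for which the linear part of
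\[
a-\tau(a)(\partial_z-\HH)
\]
lies in $\mf{k}$. It is a closed subalgebra. The second condition is the form in which constant periodic exponents enter: a shift in time determines the amount of expansion. The next lemma is the main step of the proof.

\begin{lem}\label{lem:bracket}
The space $\mf{z}=\mf{z}^-\oplus\mf{z}^0\oplus\mf{z}^+$ is a Lie subalgebra of $\mf{P}$.
\end{lem}

\begin{proof}
The space $\mf{z}$ is cut out by continuous linear functionals, namely those defining $\mf{z}^+$, $\mf{z}^-$ and $\mf{z}^0$. Let $f$ be one of them. We must show that $f$ vanishes on $[\mf{z}^+,\mf{z}^-]$.

\emph{A formal identity.} For $\xi\in\mf{P}^+$ and $\eta\in\mf{P}^-$, solve
\begin{equation}\label{eq:gauss}
e^{-\eta}e^{\xi}=e^{\Lambda^+}e^{\Lambda^0}e^{\Lambda^-}
\end{equation}
recursively by the Campbell--Hausdorff formula. Here $\Lambda^+,\Lambda^0,\Lambda^-$ are the parts of positive, zero and negative weight of a formal series
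\[
\Lambda(\xi,\eta)=\xi-\eta\pm[\xi,\eta]+\cdots,
\]
whose remaining terms are longer brackets of the weight components of $\xi$ and $\eta$. The \emph{size} of a bracket is the sum of the absolute values of the weights of its entries.

Only finitely many brackets of monomials of size at most $d$ contribute to the coefficients of degree at most $r$. To see this, note that a bracket of monomials of degrees $e_i$ has degree $2+\sum(e_i-2)$. No entry is constant, and at most $d/\lambda_1$ entries have degree one. So every $e_i$ is at most $r+d/\lambda_1$. The entries then come from a finite set of monomials of non-zero weight, and so their number is bounded as well. We may therefore write
\[
f(\Lambda(\xi,\eta))=\sum_dP_d(\xi,\eta),
\]
where $d$ runs over a discrete set and $P_d$, the sum of the terms of size $d$, is a polynomial in finitely many coefficients.

\emph{A geometric identity.} Let $p$ have period $\ell$, let $\Phi$ be a frame at $p$, and fix $x\in W^u(p)$ and $y\in W^s(p)$. Put $x_j=\varphi^{-j\ell}x$ and $y_j=\varphi^{j\ell}y$. For large $j$, the local product structure gives points $q_j\in W^u(y_j)$ and $q_j'\in W^s(x_j)$, exponentially close to $p$, with $q_j=\varphi^{\Delta_j}q_j'$ and $\Delta_j$ exponentially small. Transport $\Phi$ to a frame $\Psi_j$ at $q_j$ through $y_j$, and to a frame $\Psi_j'$ at $q_j'$ through $x_j$. Then $\Psi_j=k_j(\Psi'_j)^{\Delta_j}$, where $k_j\in K$ is exponentially close to $\Id$ in each jet. A frame carries $X$ to $\partial_z$, so
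\[
R:=\langle\Psi_j,\Psi_j'\rangle=\big(k_j\exp(\Delta_j(\HH-\partial_z))\big)_j .
\]
Compute $\langle\Phi,\Psi_j'\rangle$ along the two sides of the quadrilateral, using \eqref{eq:chain} and Lemma \ref{lem:transition}(2). With $\xi_j=\log T^+_\Phi(x_j)$ and $\eta_j=\log T^-_\Phi(y_j)$, this gives
\begin{equation}\label{eq:loop}
e^{-\eta_j}e^{\xi_j}=T^+_{\Phi_{y_j}}(q_j)\circ R\circ T^-_{\Phi_{x_j}}(q_j')^{-1}\quad\text{in }\mc{G}.
\end{equation}

\emph{Comparison.} Write $\Phi^\ell=k\Phi$. By Lemma \ref{lem:transition}(1), $\xi_j$ is obtained from $\xi_0$ by applying $(k\delta^{-\ell})^j$, and $\eta_j$ from $\eta_0$ by applying its inverse. So a bracket of size $d$ is $e^{-d\ell j}$ times a tempered sequence, and \eqref{eq:gauss} holds in $\mc{G}$ for $(\xi_j,\eta_j)$.

A factorization in $\mc{G}$ into factors of positive, zero and negative weight is unique. Indeed, the maps $F$ for which $F-\Id$ has only terms of positive weight form a subgroup, and so do those with only terms of non-positive weight. These subgroups meet trivially, and the same argument separates zero from negative weight. Thus $\Lambda^+$, $\Lambda^0$ and $\Lambda^-$ are the logarithms of the three factors in \eqref{eq:loop}.

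The outer two logarithms lie in $\mf{z}^\pm$ by Lemma \ref{lem:closure}(1). The middle one is $\log k_j+\Delta_j(\HH-\partial_z)$. Each condition defining $\mf{z}^0$ involves a finite jet, and is satisfied by this field for large $j$, because $k_j\in K$ is close to $\Id$. Hence
\[
\sum_dP_d(\xi_j,\eta_j)=0\quad\text{in }\mc{R}.
\]
Now $P_d(\xi_j,\eta_j)=e^{-d\ell j}Q_d(j)$, where $Q_d$ is a linear combination of sequences $j^m\zeta^j$ with $|\zeta|=1$. Such a combination tends to zero only if it vanishes identically. By induction on $d$, every $Q_d$ vanishes. At $j=0$ we get
\[
P_d\big(\log T^+_\Phi(x),\log T^-_\Phi(y)\big)=0\qquad\text{for all }x,y.
\]

Given $d$, choose $p$ in the open dense sets that Lemma \ref{lem:closure}(2) attaches to the polynomial $P_d$, for both signs. Applying that lemma in each variable, we see that $P_d$ vanishes on $\mf{z}^+\times\mf{z}^-$. Then so does its bilinear part. For $\xi$ of weight $w$ and $\eta$ of weight $-w'$, with $d=w+w'$, the bilinear part is $\pm f([\xi,\eta])$.
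\end{proof}

\subsection{Simplicity}
We define $\mf{s}$ to be the closed subalgebra generated by $\mf{z}^+$ and $\mf{z}^-$. It is graded, and we write $\mf{s}_w$ for its weight spaces. By Lemma \ref{lem:bracket}, its parts of positive and negative weight are exactly $\mf{z}^+$ and $\mf{z}^-$, and $\mf{s}_0\subset\mf{z}^0$. We record two consequences.

\begin{enumerate}
\item[(A)] For $w\neq0$, a field $a\in\mf{s}_w$ vanishes at $0$ if and only if $\tau([a,\mf{s}_{-w}])=0$. The weights $w>0$ for which some $a\in\mf{s}_w$ does not vanish at $0$ are exactly the $\lambda_i$. This follows from \eqref{eq:tau} and Lemma \ref{lem:closure}(3).
\item[(B)] For $a\in\mf{s}_0$, the operator $\ad a$ preserves the filtration by order. On the weight $w$ part of each finite dimensional quotient, its eigenvalues have real part $\tau(a)w$. Indeed, a series of weight zero has no linear term, $-\ad\HH$ acts on weight $w$ as multiplication by $w$, and the elements of $\mf{k}$ have imaginary eigenvalues.
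\end{enumerate}
By (A) there is $h\in\mf{s}_0$ with $\tau(h)=1$. By (B), the weight decomposition of $\mf{s}$ is the decomposition by real parts of the eigenvalues of $\ad h$.

\begin{proof}[Proof of Proposition \ref{prop:simple}]
By (A), $\mf{s}$ is not abelian. Let $\mf{a}$ be a non-zero closed ideal. It is invariant under $\ad h$, so it is graded. Every linear form in $(u,s)$ is the linear term of an element of $\mf{s}$. So an element of $\mf{a}$ of positive order can be bracketed with an element of $\mf{s}$ so as to lower its order by exactly one. Repeating this and taking the weight zero component, we find $a\in\mf{a}\cap\mf{s}_0$ with $\tau(a)\ne0$. By (B), $\ad a$ is invertible on $\mf{s}_w$ for all $w\neq0$. Thus $\mf{a}$ contains $\mf{z}^+$ and $\mf{z}^-$, and $\mf{a}=\mf{s}$.
\end{proof}

\section{Finite dimensionality}

As a closed subspace of $\R[[u,s]]$, the algebra $\mf{s}$ is linearly compact. Its elements without linear term form a proper open subalgebra that contains $\mf{s}_0$. We use Cartan's classification in the following form; see \cite{Guillemin} and, for the real case, \cite{Shnider}.

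\begin{thm}\label{thm:cartan}
An infinite dimensional, linearly compact, simple real Lie algebra is isomorphic to the algebra of all formal vector fields $W_m$, of divergence free fields $S_m$ $(m\ge2)$, of Hamiltonian fields $H_{2m}$, or of contact fields $K_{2m+1}$ $(m\ge1)$, over $\K=\R$ or $\C$. In each of these, the fields that vanish at the origin form a subalgebra containing every proper open subalgebra.
\end{thm}

\begin{lem}\label{lem:rank_one}
If $\mf{s}$ is infinite dimensional, then it is $W_1$ or $H_2$ over $\K$.
\end{lem}

\begin{proof}
Realize $\mf{s}$ as in Theorem \ref{thm:cartan}. Then the fields in $\mf{s}_0$ vanish at the origin. Let $\mf{l}$ be the algebra of linear parts of the fields that vanish at the origin. It is algebraic, and its real rank is $m$, $m-1$, $m$ or $m+1$ in the four cases.

Let $h'\in\mf{l}$ be the hyperbolic part of the linear part of $h$. The image of $\mf{s}_0$ in $\mf{l}$ is the weight zero part of $\mf{l}$, which is the centralizer of $h'$. So it contains a maximal $\R$-split toral subalgebra $\mf{t}$ through $h'$. Lift $b\in\mf{t}$ to $a\in\mf{s}_0$, and apply (B) to the quotient of $\mf{s}$ by the fields vanishing at the origin. This gives $b=\tau(a)h'$. Hence $\mf{l}$ has real rank one, and the only possibilities are $W_1$ and $S_2=H_2$.
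\end{proof}

Both of these algebras are compatible with (A) and (B). To exclude them we use the fact that, by Lemma \ref{lem:transition}(3), a coefficient of weight greater than $\lambda_n$ has increments that are $o(\rho)$.

\begin{lem}\label{lem:not_W}
The algebra $\mf{s}$ is not $W_1$.
\end{lem}

\begin{proof}
Suppose that it is. The linear part of $h$ has non-zero real part, so we can choose a coordinate $\sx$ in which $h$ is linear. Exchanging the roles of stable and unstable if necessary, $L_j=\sx^{j+1}\partial_\sx$ has weight $j\lambda$ for some $\lambda>0$ and all $j\ge-1$. The only negative weight is $-\lambda$, so all the $\lambda_i$ equal $\lambda$.

The algebra $\mf{z}^+$ is the closed $\K$-span of $L_1,L_2,\ldots$, and no bracket of its elements involves $L_2$. So the real part $f$ of the coefficient of $L_2$ is a non-zero homomorphism $\mf{z}^+\to\R$ of weight $2\lambda$. Put $g(x)=f(\log T^+_\Phi(x))$. By Lemma \ref{lem:transition},
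\[
g(x')-g(x)=f(\log T^+_{\Phi_x}(x'))=O(\rho^{2-\epsilon}),
\]
where $\rho$ is the distance from $x$ to $x'$. Hence $g$ is identically zero on $W^u(p)$, for every frame $\Phi$. This contradicts Lemma \ref{lem:closure}(2).
\end{proof}

\begin{lem}\label{lem:not_H}
The algebra $\mf{s}$ is not $H_2$.
\end{lem}

\begin{proof}
Suppose that $\mf{s}=\K[[\sx,\sy]]/\K$ with the Poisson bracket. By the formal Birkhoff normal form, we may assume that $h$ is a series in $\sx\sy$ and that $\sx^a\sy^b$ has weight $(a-b)\lambda$, with $\lambda>0$. By (B), $\tau$ is a non-zero multiple of the real part of the coefficient of $\sx\sy$. We have
\[
\{\sx^a\sy^b,\sx^{a'}\sy^{b'}\}=(ab'-a'b)\,\sx^{a+a'-1}\sy^{b+b'-1}.
\]
So the only monomials of positive weight that pair non-trivially under $\tau([\cdot,\cdot])$ are $\sx$, $\sx^2\sy$ and $\sx^2$. By (A), $\lambda_n=2\lambda$. Moreover, the stabilizer of $0\in\V$ in $\exp\mf{z}^+$, which is connected, has as Lie algebra the closed span $\mf{i}$ of the other monomials of positive weight.

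Let $\mf{b}$ and $\mf{c}$ consist of the elements of $\mf{z}^+$ of order at least $2$ and at least $4$ in $(\sx,\sy)$. Then $\mf{c}$ is an ideal in the subalgebra $\mf{b}$, and $\mf{i}=\mf{c}\oplus\K\sx^3$. The quotient $\mf{b}/\mf{c}$ is the Heisenberg algebra with basis $\sx^2$, $\sx^2\sy$, $\sx^3$, where $\{\sx^2,\sx^2\sy\}=2\sx^3$.

Fix a frame $\Phi$ at $p$. Let $Y$ be the set of $x\in W^u(p)$ near $p$ for which $T^+_\Phi(x)(0)$ lies in the orbit of $0$ under $\exp\mf{b}$. Since $\mf{i}\subset\mf{b}$, for $x\in Y$ we have $T^+_\Phi(x)\in\exp\mf{b}$. Write
\[
\log T^+_\Phi(x)=\alpha(x)\,\sx^2+\beta(x)\,\sx^2\sy+\gamma(x)\,\sx^3\mod\mf{c}.
\]
The orbit is $\exp\mf{b}/\exp\mf{i}\cong\K^2$. So by Lemma \ref{lem:transition}(4), $Y$ is a smooth submanifold on which $(\alpha,\beta)$ are smooth coordinates.

For $x,x'\in Y$ at distance $\rho$, the coefficient of $\sx^3$ in the logarithm of $T^+_{\Phi_x}(x')=T^+_\Phi(x)^{-1}T^+_\Phi(x')$ is
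\[
\gamma(x')-\gamma(x)\mp\big(\alpha(x)\beta(x')-\alpha(x')\beta(x)\big).
\]
It has weight $3\lambda$, so it is $O(\rho^{3/2-\epsilon})$. Thus $\gamma$ is $C^1$ on $Y$, with $d\gamma=\pm(\alpha\,d\beta-\beta\,d\alpha)$. This is impossible, because the right side is not closed.
\end{proof}

\begin{rem}
For $\K=\R$, the algebra in Lemma \ref{lem:not_H} is a formal model of a contact flow with the exponents of the complex hyperbolic plane. It has Jordan blocks, since bracketing with $(\sx\sy)^2$ sends $\sx$ to a multiple of $\sx^2\sy$. So Jordan blocks cannot be excluded by the algebra alone.
\end{rem}

\section{Smoothness of the splitting}

\begin{proof}[Proof of Proposition \ref{prop:smooth}.]
By Proposition \ref{prop:simple} and Lemmas \ref{lem:rank_one}, \ref{lem:not_W} and \ref{lem:not_H}, $\mf{s}$ is a finite dimensional simple Lie algebra. Let $\kappa$ be its Killing form. The derivation that multiplies $\mf{s}_w$ by $w$ is inner, say $\ad e$. By (B), for $a\in\mf{s}_0$ we have $\kappa(e,a)=C\tau(a)$, where $C=\sum w^2\dim\mf{s}_w>0$. Hence for $a\in\mf{s}_w$ and $b\in\mf{s}_{-w}$,
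\[
C\tau([a,b])=\kappa([e,a],b)=w\,\kappa(a,b).
\]
The form $\kappa$ pairs $\mf{s}_w$ and $\mf{s}_{-w}$ non-degenerately. So by (A) no non-zero element of $\mf{z}^+$ vanishes at $0$. Therefore $T\mapsto T(0)$ is a diffeomorphism from the unipotent group $\exp\mf{z}^+$ onto the $u$-plane.

Let $\Phi$ be a bounded frame at $p$. By Lemma \ref{lem:transition}(4), $T^+_\Phi(x)(0)$ is a smooth function of $x\in W^u_{loc}(p)$. By what we have just shown, so is every coefficient of $T^+_\Phi(x)$. Using Lemma \ref{lem:transition}(4) again, we see that the derivative of
\[
\Phi_x=T^+_\Phi(x)^{-1}\circ\big(T^+_\Phi(x)\circ\Phi_x\big)
\]
at $x$ is a smooth function of $x$, with bounds independent of $p$. This derivative carries $E^s(x)$ to the $s$-plane. So $E^s$ is uniformly $C^\infty$ along $W^u$. It is always uniformly $C^\infty$ along $W^{cs}$. By Journ\'e's lemma \cite{Journe} it is $C^\infty$. The argument for $E^u$ is the same.
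\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}.]
Locally symmetric geodesic flows have constant periodic exponents, and so do the flows with which they share a finite cover. Conversely, suppose that $\varphi^t$ has constant periodic exponents. By Proposition \ref{prop:smooth} its stable and unstable bundles are $C^\infty$. The main theorem of \cite{BFL} then provides a closed $1$-form $\beta$, with $1+\beta(X)>0$, such that the flow of $X'=X/(1+\beta(X))$ is smoothly conjugate, up to finite covers, to a locally symmetric geodesic flow. It remains to remove $\beta$.

A closed orbit $\gamma$ of period $\ell$ for $X$ has period $\ell+\int_\gamma\beta$ for $X'$, and the same Poincar\'e map. Both flows have constant periodic exponents. So there is a constant $c$ such that $\int_\gamma\beta=c\ell$ for every $\gamma$. By the smooth Liv\v{s}ic theorem \cite{LMM}, $\beta(X)=c+Xv$ for a $C^\infty$ function $v$. Since $\beta$ is closed,
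\[
c\int_M\theta\wedge(d\theta)^n=\int_M\beta(X)\,\theta\wedge(d\theta)^n=\int_M\beta\wedge(d\theta)^n=0 .
\]
Thus $c=0$, and the diffeomorphism $p\mapsto\varphi^{v(p)}p$ carries $X'$ to $X$.
\end{proof}

\section{Flows without a contact form}\label{sec:example}

Let $\Gamma\backslash\mathbb{H}^3$ be a closed hyperbolic $3$-manifold that fibers over the circle. The fundamental group of the fiber is normal in $\Gamma$, so $\Gamma$ acts on its circle at infinity $S^1$. This action is minimal. Cannon and Thurston \cite{CT} construct a continuous equivariant surjection
\[
c\colon S^1\to S^2=\partial\mathbb{H}^3 .
\]
They show that it identifies only endpoints of leaves, and vertices of complementary polygons, of the two invariant laminations of the monodromy. In particular the preimages of points are finite and of bounded cardinality.

We use the ball model. For $\gamma\in\Gamma$ and $x\in S^2$, let $|\gamma'(x)|$ be the conformal factor. Then
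\begin{equation}\label{eq:mobius}
|\gamma x-\gamma x'|^2=|\gamma'(x)|\,|\gamma'(x')|\,|x-x'|^2 .
\end{equation}
Define a finite Borel measure on $S^1$ by
\[
\mu(A)=\int_{S^2}\#\big(A\cap c^{-1}(x)\big)\,dx ,
\]
where $dx$ is spherical area. It has no atoms, and by equivariance
\begin{equation}\label{eq:conformal}
\mu(\gamma A)=\int_A|\gamma'(c(y))|^2\,d\mu(y).
\end{equation}
Its support is non-empty and invariant, so it is all of $S^1$.

\begin{proof}[Proof of Theorem \ref{thm:example}.]
Let $Q=\Gamma\backslash(\mathbb{H}^3\times S^1)$. This is a closed topological $4$-manifold, and a circle bundle over $\Gamma\backslash\mathbb{H}^3$. The flow moves $(b,y)$ at unit speed along the geodesic from $c(y)$ through $b$, keeping $y$ fixed. Let $x\in S^2$ be the forward endpoint of this geodesic, and let
\[
t=\log\frac{1-|b|^2}{|x-b|^2}.
\]
Then $(b,y)\mapsto(x,y,t)$ is a homeomorphism onto $\{(x,y):x\ne c(y)\}\times\R$. In these terms the flow is translation in $t$, and $\gamma$ acts by
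\[
(x,y,t)\mapsto(\gamma x,\ \gamma y,\ t-\log|\gamma'(x)|).
\]

We now define charts. Take an open arc $I\subset S^1$, a point $y_0\in I$, and an open set $U\subset S^2$ whose closure misses $c(\overline I)$. On $U\times I\times\R$ we replace $y$ by
\[
\sigma=\int_{y_0}^{y}\frac{d\mu(y')}{|x-c(y')|^4}.
\]
Since $\mu$ has full support and no atoms, $\sigma$ is continuous and strictly monotone in $y$. So $(x,\sigma,t)$ is a chart. Two such functions $\sigma$ differ locally by integrals over fixed arcs, and these are real analytic functions of $x$. By \eqref{eq:mobius} and \eqref{eq:conformal}, $\gamma$ multiplies the measure being integrated by $|\gamma'(x)|^{-2}$. So all changes of charts on $Q$ have the form
\[
(x,\sigma,t)\mapsto\big(\gamma x,\ \pm|\gamma'(x)|^{-2}\sigma+B(x),\ t-\log|\gamma'(x)|\big),
\]
with $B$ real analytic. This makes $Q$ a real analytic manifold on which the flow is analytic. The volume $dx\,d\sigma\,dt$ is globally defined and invariant.

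The flag $\R\partial_\sigma\subset\R\partial_\sigma\oplus\R\partial_t\subset TQ$ is also globally defined and invariant. So are the norm $e^{-2t}|d\sigma|$ on $\R\partial_\sigma$ and the Euclidean norm $e^t|dx|$ on the quotient $TQ/(\R\partial_\sigma\oplus\R\partial_t)$, except that the time $r$ map of the flow multiplies them by exactly $e^{-2r}$ and $e^{r}$. As $Q$ is compact, the graph transform lifts the expanded quotient to an invariant subbundle $E^u$. So the flow is Anosov, with $E^s=\R\partial_\sigma$. The Poincar\'e map of an orbit of period $\ell$ is the direct sum of $\pm e^{-2\ell}$ and $e^\ell$ times an orthogonal map of the plane. This proves (1).

Every invariant measure has unstable exponents $1,1$. By Ruelle's inequality its entropy is at most $2$, and by Pesin's formula the volume has entropy $2$. This proves (2).

The group $\pi_1(Q)$ surjects onto $\Gamma$, so it is not virtually solvable. A global cross section would carry a codimension one Anosov diffeomorphism. By the Franks--Newhouse theorem it would be a torus, and $\pi_1(Q)$ would be solvable. By Tomter's classification \cite{Tomter}, an algebraic Anosov flow is either a suspension over an infranilmanifold or has $\dim E^s=\dim E^u$. In dimension four only the first is possible, and then the fundamental group is virtually solvable. This proves (3).
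\end{proof}

\appendix

\section{Cocycles with constant periodic exponents}

The two lemmas proved here are versions for flows of results of DeWitt and Gogolev \cite{DG} and of Kalinin and Sadovskaya \cite{KS13}. See also \cite{Bu1,Bu2}.

\begin{proof}[Proof of Lemma \ref{lem:splitting}.]
Let $\Sigma$ be the sum of the $i$ largest exponents, counted with multiplicity. Put $B^t=e^{-\Sigma t}\bigwedge^iA^t$. Over every closed orbit $B^t$ has spectral radius one. By Kalinin's theorem \cite[Thm.~1.3]{Kalinin}, a H\"older cocycle over a transitive subshift of finite type with this property grows subexponentially. Applying this to the return cocycle of a Markov family gives $\|B^t\|\le C_\epsilon e^{\epsilon t}$ for $t\ge0$.

Given $q$ and a large $t$, choose a closed orbit of period $3t+O(1)$ that shadows $\varphi^{[-t,2t]}q$. By the upper bound on the outer thirds, $B^t$ has norm at least $c_\epsilon e^{-2\epsilon t}$ along the middle third of this orbit. There the two orbits are exponentially close in $t$. Telescoping, and using the upper bound again, we see that the two values of $B^t$ are exponentially close. Hence $\|B^t(q)\|\ge c'_\epsilon e^{-2\epsilon t}$.

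So the singular values of $A^t$ are $e^{\chi t+o(t)}$, uniformly in $q$. By the criterion of Bochi and Gourmelon \cite{BG}, each gap between exponents gives a dominated splitting. This yields the H\"older bundles $\mc{V}_\chi$ and their growth rates. A uniformly tempered H\"older cocycle is fiber bunched, and the maps $H_{pq}$ are its holonomies \cite[Prop.~4.2]{KS13}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:unimodular}.]
Let $p_0$ be the periodic base point, and let $A$ be the linear holonomy around its orbit. Each orbit homoclinic to that of $p_0$ gives a loop, made of an unstable segment, an orbit segment and a stable segment. Let $S$ be the semigroup generated by $A$ and the linear holonomies of these loops.

Let $g_1,\ldots,g_r$ be such holonomies. For large $j$ there is a closed orbit that follows the corresponding excursions, separated by $2j$ turns around the orbit of $p_0$. Normalize its return map by $e^{-\chi t}$ on each $\mc{V}_\chi$, where $t$ is the period. The result has eigenvalues of modulus one. By the defining property of holonomies, it is conjugate to $g_rA^{2j}\cdots g_1A^{2j}+o(1)$. Hence
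\[
|\tr(g_rA^{2j}\cdots g_1A^{2j})|\le 2n+1+o(1).
\]
This trace is a linear combination of sequences $j^m\zeta^j$ with $|\zeta|=1$. As it is bounded, it is almost periodic, so the bound $2n+1$ holds at $j=0$. The same argument applies when some of the $g_i$ equal $A$. Thus traces are bounded on $S$.

By Burnside's theorem, $S$ is block triangular over $\C$ with bounded diagonal blocks. In particular its eigenvalues have modulus at most one. As $S$ preserves volume, they have modulus exactly one. So the inverses of the diagonal blocks are bounded too. It follows that all eigenvalues of the closed group generated by $S$ have modulus one.

This group contains the linear parts of $K$. Indeed, $W^{cs}(p_0)$ and $W^{cu}(p_0)$ are dense, so any loop can be approximated by loops whose legs lie in these two leaves. Such a loop is a product of homoclinic loops, turns around the orbit of $p_0$, and their inverses.
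\end{proof}

\end{document}
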